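# Low crossings of the planar Gaussian free field at constant height

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the discrete Gaussian free field in a planar box of side $N$ has macroscopic crossings along which its absolute value is bounded by a constant independent of $N$. The best bound previously known to us is $C\sqrt{\log\log N}$. We also show that the massive field percolates in a fixed bounded interval, uniformly in the mass, and that low crossings can be found along cluster boundaries of the critical random walk loop-soup.

These results follow from an inequality valid on every graph of bounded degree. If the discrete critical loop-soup is allowed to jump from its highly occupied vertices, then its connection probabilities remain below those of the loop-soup on the cable graph. We derive this inequality from a lattice form of the general restriction property studied by Qian.

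## 1 Introduction

The discrete Gaussian free field (DGFF) in a planar box of side $N$ is of order $\sqrt{\log N}$ at a typical vertex. Its contour lines are nevertheless macroscopic, and the field next to them is of order one on average [SS]. It is not bounded there, because a long contour line meets many large local fluctuations. The purpose of this paper is to show that these fluctuations can all be avoided.

### 1.1 Motivation

Let $\Lambda_n=[-n,n]^2\cap\mathbb Z^2$. Let $\varphi_N$ be the DGFF on $\Lambda_N$ with zero boundary values, whose density is proportional to $\exp(-\frac12\sum_{\{x,y\}}(\varphi(x)-\varphi(y))^2)$, the sum being over edges. For $m>0$, the massive field $\varphi_N^m$ has the extra factor $\exp(-\frac{m^2}2\sum_x\varphi(x)^2)$, and $\varphi^m$ is its limit on $\mathbb Z^2$. A *path* makes nearest-neighbour steps, and a $*$-*path* may also make diagonal steps.

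**Question 1.1.** Is there a finite $\lambda$ such that $\{|\varphi_N|\le\lambda\}$ contains macroscopic paths with probability bounded from below, uniformly in $N$?

Aru, Garban and Sepúlveda [AGS] studied the *exit set*, obtained by exploring the field from the boundary until it leaves a given ball. They proved that it is degenerate for fields with at least two components, and recorded the conjecture that it is macroscopic for the scalar field. The scalar case is delicate because the discrete field can jump from above $\lambda$ to below $-\lambda$ across a single edge.

Gao, Nolin and Qian [GNQ1, GNQ2] approached the question through the random walk loop-soup. At intensity $c=1$, its occupation field has the law of $\varphi_N^2/2$. For each $c<1$, they found crossings on which the occupation field is bounded. For $c=1$, their work and the arm estimates of [BGNQ] give crossings with $|\varphi_N|\le C\sqrt{\log\log N}$. To our knowledge, this is the best bound to date.

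The case $c=1$ is borderline. The exponent governing close encounters of two clusters is then exactly $2$, so each of the $\log N$ scales contributes equally to a first moment estimate. A similar borderline appears in [Q], where the generalized disconnection exponent $\eta_4(4)=2$ gives dimension zero to the double points on critical cluster boundaries.

### 1.2 Main results on two-sided level sets

Our first result answers Question 1.1 in a quantitative form.

**Theorem 1.2.** *There exist $b,C>0$ such that the following holds for all $N\ge2$ and $\lambda>0$. With probability at least $1-Ce^{-b\lambda}$, every $*$-path in $\{|\varphi_N|>\lambda\}$ has diameter at most $CNe^{-b\lambda}$.*

**Theorem 1.3.** *There exists $\lambda_0<\infty$ such that, for every $m\in(0,1]$, the set $\{|\varphi^m|\le\lambda_0\}$ almost surely contains an infinite path.*

We add some comments on these statements.

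- Fix a rectangle $\mathcal R\subset[-1,1]^2$, and let $H_N$ be the minimum of $\max|\varphi_N|$ over left-right crossings of $N\mathcal R$. By planar duality, $\mathbb P(H_N>\lambda)\le C_{\mathcal R}e^{-b\lambda}$ for all large $N$. In particular, $(H_N)$ is tight.

- On the event of Theorem 1.2, the exit set at height $\lambda$ comes within distance $CNe^{-b\lambda}+2$ of every vertex. It is therefore macroscopic for all large $\lambda$.

- The height cannot be taken small. Given all the other values, the field at a vertex lies in $[-\lambda,\lambda]$ with probability at most $2\lambda$. For small $\lambda$, the two-sided level set is thus dominated by subcritical Bernoulli percolation.

- The density of the percolating set in Theorem 1.3 tends to zero as $m\to0$.

### 1.3 Main result on the critical loop-soup

Consider the random walk loop-soup of intensity $c=1$ inside $\Lambda_N$, with occupation field $\ell$ (see Section 2.1). We call a path of the dual lattice *$\lambda$-clear* if no loop uses an edge that it crosses, and if on one of its two sides all endpoints of the crossed edges satisfy $\ell\le\lambda^2/2$.

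**Theorem 1.4.** *There exist $\lambda_0,C<\infty$ with the following properties.*

1. *With probability at least $1-C/\sqrt{\log N}$, a $\lambda_0$-clear circuit surrounds $\Lambda_{N/2}$.*
2. *For every rectangle $\mathcal R\subset[-1,1]^2$, the probability that a $\lambda_0$-clear path crosses $N\mathcal R$ from left to right is bounded from below as $N\to\infty$.*

If $\mathcal R$ reaches the left side of the box, then no cluster surrounds the crossing, so it lies in the carpet of the loop-soup. Since removing loops preserves clear paths, the same $\lambda_0$ works for all $c\le1$.

### 1.4 Main result on connection probabilities

The three theorems above come from a comparison that uses neither planarity nor arm exponents.

Let $(V,E)$ be a finite graph with killing rates $\kappa_x\ge0$, not identically zero on any component. Suppose that
$$\rho_x:=\deg(x)+\kappa_x\le\Delta\qquad\text{for all }x\in V .$$
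For $A,B\subset V$, we write $B\leftrightarrow A$ if a cluster of the critical loop-soup on the cable graph meets both sets.

**Definition 1.5 (Loop-soup with jumps).** Fix $\lambda>0$ and an integer $R\ge1$, and sample the discrete critical loop-soup on $V$. A vertex $x$ is *high* if $\ell_x>\lambda^2/2$. Let $\Gamma$ be the smallest set that contains $B$, all vertices of each loop that it meets, and all vertices within graph distance $R$ of each of its high vertices. We write $B\rightsquigarrow A$ if $\Gamma\cap A\ne\emptyset$.

**Theorem 1.6.** *For all $\Delta\ge2$ and $R\ge1$, there exists $\lambda_0(\Delta,R)<\infty$ such that, on every graph as above, for all $\lambda\ge\lambda_0$ and all $A,B\subset V$,*
$$\mathbb P(B\rightsquigarrow A)\le\mathbb P(B\leftrightarrow A).$$

The inequality does not come from an inclusion of edge sets, since an edge at a high vertex is closed in the cable model with positive probability.

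Combined with the two-point formula of [L1], Theorem 1.6 gives the following bound for the free field $\varphi$ with Green's function $G$ on any such graph:
$$\mathbb P\big(x\text{ and }y\text{ are connected in }\{|\varphi|>\lambda_0\}\big)\le\frac2\pi\arcsin\frac{G(x,y)}{\sqrt{G(x,x)G(y,y)}} .$$
No bound on the variance of $\varphi$ is assumed.

### 1.5 Outline of the paper

Section 2 recalls facts about loop-soups and explains how the general restriction property enters. Section 3 proves Theorem 1.6. Section 4 estimates the crossing probabilities of cable clusters, and Section 5 deduces Theorems 1.2–1.4. Section 6 contains further remarks, and Appendix A a Gaussian estimate.

The letters $b$ and $C$ denote positive constants that may change from line to line. We ignore integer parts in the sizes of boxes.

## 2 Relation between loop-soups and general restriction

In this section, we collect the known results that we need and state the restriction property of cable clusters.

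### 2.1 Background on loop-soups

The random walk on $V$ crosses each edge at rate one and is killed at rate $\kappa_x$. Zero boundary values in a box are represented by killing. For $F\subset V$, let $G_F$ be the Green's function of the walk that is also killed on $F$.

The loop measure is
$$\mu=\sum_{x\in V}\int_0^\infty\frac{dt}t\,p_t(x,x)\,\mathbb P^t_{x,x},$$
where $\mathbb P^t_{x,x}$ is the law of the bridge. It includes constant loops. The loop-soup of intensity $c$ is the Poisson process with intensity measure $c\mu/2$, and $\ell_x$ is the total time that its loops spend at $x$. From now on, $c=1$.

Let $\mathbb P_F$ be the law of the soup after removing the loops that meet $F$. Let $\mu_F(F_1,F_2)$ be the mass of the non-constant loops that avoid $F$ and meet both $F_1$ and $F_2$. We omit $F$ when it is empty. The next two facts are in [LJ].

**(F1)** Under $\mathbb P_F$, the field $\ell$ has the law of $\varphi^2/2$, where $\varphi$ is centred Gaussian with covariance $G_F$.

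**(F2)** For pairwise disjoint $F,F_1,F_2$,
$$\mu_F(F_1,F_2)=\log\det\big(G_F|_{F_1}\big)-\log\det\big(G_{F\cup F_2}|_{F_1}\big).$$

The *cable graph* replaces each edge by a segment of length one. Killing at $x$ is represented by a pendant cable of length $1/\kappa_x$ with an absorbing end. We write $\widetilde\mu$ for the Brownian loop measure on the cable graph, and $\widetilde\mu(K,F)$ for the mass of the loops that meet both $K$ and $F$. Formula (F2) also holds for finite sets of cable points. The following is due to Lupu [L1].

**(F3)** The prints of the cable loops on $V$ are distributed according to $\mu$. The clusters of the cable soup, whose intensity measure is $\widetilde\mu/2$, can be coupled to equal the sign clusters of the cable free field. Given the sign clusters that meet a set $A\subset V$, the field in their complement is a cable free field with zero boundary values. Given its values at the vertices, it consists of independent Brownian bridges on the cables.

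We also use the Harris–FKG inequality and the Mecke formula for Poisson processes [LP].

### 2.2 The restriction property of cable clusters

The general restriction measures of [Q, Definition 1.3] are random sets whose law changes, when part of the domain is removed, by the exponential of the mass of loops joining the set to the removed part. Attaching loop-soup clusters to a standard restriction sample produces such a set [Q, Lemma 2.1]; see also [LSW, WW]. The same mechanism works on a graph.

Fix $A\subset V$. Let $\widetilde K$ be the union of $A$ and the cable clusters that meet it, and let $K=\widetilde K\cap V$.

**Lemma 2.1.** *For every $\gamma\subset V$,*
$$\mathbb E\Big[\mathbf 1_{K\cap\gamma=\emptyset}\,\exp\big(\tfrac12\widetilde\mu(\widetilde K,\gamma)\big)\Big]\le\mathbf 1_{A\cap\gamma=\emptyset}.$$

*Proof.* We may assume that $A\cap\gamma=\emptyset$. Let $\widetilde K^\gamma$ be built like $\widetilde K$, using only the loops that avoid $\gamma$. The event $K\cap\gamma=\emptyset$ occurs exactly when no loop meets both $\gamma$ and $\widetilde K^\gamma$, and in that case $\widetilde K=\widetilde K^\gamma$. Given $\widetilde K^\gamma$, it has probability $\exp(-\frac12\widetilde\mu(\widetilde K^\gamma,\gamma))$. The expectation therefore equals $\mathbb P(\widetilde\mu(\widetilde K^\gamma,\gamma)<\infty)$. ∎

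We will apply Lemma 2.1 with $\gamma$ equal to an independent copy of $\Gamma$, and then integrate over $\Gamma$ first. Testing a restriction measure against an independent cluster is the idea used by Cai and Gao [CG] to prove uniqueness of general restriction measures.

Without jumps, $\Gamma$ would satisfy a restriction property with the discrete mass $\mu(K,\Gamma)$. The jumps add an error term. On the other hand, $\widetilde\mu(\widetilde K,\Gamma)$ exceeds $\mu(K,\Gamma)$, because $\widetilde K$ protrudes into the edges around $K$. We will show that this surplus pays for the error. Balancing a gain against a loss in this way is in the spirit of Aizenman and Grimmett [AG], although we use no differential inequality.

## 3 Proof of Theorem 1.6

In this section, we fix a nonempty set $k\subset V$, which will be the value of $K$. For $j\ge1$, let $S_j$ be the set of vertices outside $k$ within graph distance $j$ of $k$, and put $S=S_1$. For $\gamma\subset V\setminus k$, define
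$$I(k,\gamma)=|S\cap\gamma|+\mu_k(S,\gamma).$$
Both the error and the surplus will be compared with $I(k,\gamma)$.

### 3.1 The cost of the jumps

Let $\mathsf{Low}$ be the event that no vertex of $S_R$ is high.

**Lemma 3.1.** *For every $\varepsilon>0$, if $\lambda$ is large enough in terms of $\varepsilon$, $\Delta$ and $R$, then for all $k$ and $\gamma$ as above,*
$$\mathbb P_{k\cup\gamma}(\mathsf{Low})\le e^{\varepsilon I(k,\gamma)}\,\mathbb P_k(\mathsf{Low}).$$

*Proof.* Put $D(x)=G_k(x,x)-G_{k\cup\gamma}(x,x)$. We proceed in three steps.

*Step 1: reduction to $D$.* Under $\mathbb P_k$, write $\ell=\ell'+\ell''$, where $\ell'$ comes from the loops that avoid $\gamma$ and $\ell''$ from those that meet it. Let
$$E_x=\{\ell''_x>0,\ \ell_x>\lambda^2/2\}.$$
The event $\mathsf{Low}$ holds as soon as $\ell'\le\lambda^2/2$ on $S_R$ and no $E_x$ with $x\in S_R$ occurs. These conditions are decreasing, so the FKG inequality gives
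$$\mathbb P_k(\mathsf{Low})\ge\mathbb P_{k\cup\gamma}(\mathsf{Low})\prod_{x\in S_R}\big(1-\mathbb P_k(E_x)\big).\tag{3.1}$$

Fix $x\in S_R$, and write $g=G_k(x,x)$ and $g'=G_{k\cup\gamma}(x,x)$. We have $1/\Delta\le g\le R$, where the upper bound holds because $g$ is at most the effective resistance from $x$ to $k$. Take $s=1/(2R)$. By (F1) and (F2),
$$\mathbb E_k[e^{s\ell_x}]=(1-sg)^{-1/2},\qquad\mathbb E_k[e^{s\ell_x};\,\ell''_x=0]=(1-sg')^{-1/2}(g'/g)^{1/2}.$$
Using $1-\sqrt z\le1-z$ for $z\in[0,1]$, we get
$$\mathbb E_k[e^{s\ell_x};\,\ell''_x>0]\le(1-sg)^{-1/2}\,\frac{g-g'}{g(1-sg')}\le3\Delta\,D(x).$$
Hence $\mathbb P_k(E_x)\le3\Delta e^{-\lambda^2/(4R)}D(x)$. This is at most $1/2$ for large $\lambda$, and then (3.1) yields
$$\log\frac{\mathbb P_{k\cup\gamma}(\mathsf{Low})}{\mathbb P_k(\mathsf{Low})}\le6\Delta e^{-\lambda^2/(4R)}\sum_{x\in S_R}D(x).\tag{3.2}$$

*Step 2: reduction to $S$.* Give a finite path $\omega$ the weight $\prod_i\rho_{\omega_i}^{-1}$. Then $D(x)$ is the total weight of the paths from $x$ to $x$ that avoid $k$ and meet $\gamma$.

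For $x\in S_R$, follow a geodesic from $x$ to $k$, and let $x'\in S$ be its last vertex outside $k$. Adding this geodesic segment at both ends of a path shows that $D(x')\ge\Delta^{-2R}D(x)$. Each $x'$ arises from at most $\Delta^R$ vertices $x$, so
$$\sum_{x\in S_R}D(x)\le\Delta^{3R}\sum_{x\in S}D(x).\tag{3.3}$$

*Step 3: a trace bound.* Every vertex of $S$ has an edge to $k$. The Dirichlet form of a function $f$ vanishing on $k$ is thus at least $\sum_{x\in S}f(x)^2$. It follows that $G_k|_S\le\mathrm{Id}$ as quadratic forms.

Let $k'=k\cup(S\cap\gamma)$. The matrix $(G_k-G_{k'})|_S$ lies between $0$ and $\mathrm{Id}$ and has rank at most $|S\cap\gamma|$. Its trace is therefore at most $|S\cap\gamma|$.

Next, let $M_1$ and $M_0$ be the restrictions of $G_{k'}$ and $G_{k\cup\gamma}$ to $S\setminus\gamma$, and put $M_t=tM_1+(1-t)M_0$. Since $0<M_0\le M_1\le\mathrm{Id}$, fact (F2) gives
$$\mu_k(S,\gamma)\ge\mu_{k'}(S\setminus\gamma,\gamma\setminus S)=\int_0^1\operatorname{Tr}\big[M_t^{-1}(M_1-M_0)\big]\,dt\ge\operatorname{Tr}(M_1-M_0).$$
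Adding the two traces, we obtain $\sum_{x\in S}D(x)\le I(k,\gamma)$. Together with (3.2) and (3.3), this proves the lemma. ∎

We can now state an approximate restriction property for $\Gamma$. Let
$$\mathbb Q_k=\mathbb P_k(\,\cdot\mid\mathsf{Low}).$$
If $k\cap B=\emptyset$, then $\Gamma\cap k=\emptyset$ holds $\mathbb Q_k$-almost surely, because neither a loop nor a jump can enter $k$.

**Lemma 3.2.** *For $\varepsilon$ and $\lambda$ as in Lemma 3.1, and all $\gamma\subset V\setminus k$,*
$$\mathbb Q_k(\Gamma=\gamma)\le\mathbb P(\Gamma=\gamma)\exp\big(\tfrac12\mu(k,\gamma)+\varepsilon I(k,\gamma)\big).$$

*Proof.* The event $\{\Gamma=\gamma\}$ depends only on the loops that meet $\gamma$, since these determine which vertices of $\gamma$ are high. On this event, none of them meets $k$. Hence
$$\mathbb P(\Gamma=\gamma)=\mathbb P_k(\Gamma=\gamma)\exp\big(-\tfrac12\mu(k,\gamma)\big).$$
On $\mathsf{Low}$, the loops avoiding $\gamma$ do not by themselves make any vertex of $S_R$ high. These loops are independent of $\{\Gamma=\gamma\}$, so
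$$\mathbb P_k(\{\Gamma=\gamma\}\cap\mathsf{Low})\le\mathbb P_k(\Gamma=\gamma)\,\mathbb P_{k\cup\gamma}(\mathsf{Low}).$$
Divide by $\mathbb P_k(\mathsf{Low})$ and apply Lemma 3.1. ∎

### 3.2 The surplus from the cables

In this subsection, we assume that $\mathbb P(K=k)>0$. For adjacent vertices $y$ and $x$, let $p_{yx}$ be the point of the cable between them at distance $1/4$ from $y$.

**Lemma 3.3.** *There exists $b_0=b_0(\Delta)>0$ such that, whenever $y\in k$ and $x\notin k$ are adjacent,*
$$\mathbb P(p_{yx}\in\widetilde K\mid K=k)\ge b_0 .$$

*Proof.* Let $\mathcal J$ be the set of cable loops that visit $y$ and $p_{yx}$, and that do not reach the midpoint of any edge at $y$. By (F2),
$$\theta:=\tfrac12\widetilde\mu(\mathcal J)=\tfrac12\log\Big(1+\frac2{2\deg(y)+\kappa_y}\Big)\ge\tfrac12\log\Big(1+\frac1\Delta\Big).$$

Let $\mathcal G$ be the event that, on every edge from $y$ to a vertex outside $k$, the cable field has a zero at distance at least $1/2$ from $y$. On $\{K=k\}\cap\mathcal G$, adding a loop of $\mathcal J$ to the soup does not change $K$.

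We claim that $\mathbb P(\mathcal G\mid\widetilde K)\ge b(\Delta)>0$ on $\{K=k\}$. Given $\widetilde K$, the field at each neighbour $x'\notin k$ of $y$ is centred Gaussian with variance at most $1$, by (F3). With probability at least $1/2$, all these values are at most $M=\sqrt{2\Delta}$ in absolute value. Condition on the vertex values, and let $a\in(0,1)$ be the length of the edge $yx'$ that is covered by $\widetilde K$.

- If $a\ge1/2$, then the tip of $\widetilde K$ is the required zero.
- If $a<1/2$, then the value at the midpoint is Gaussian with mean $w\varphi(x')$ and variance $w/2$, where $w=(\frac12-a)/(1-a)\le\frac12$. Its sign is opposite to that of $\varphi(x')$ with probability at least $\mathbb P(\mathcal N(0,1)>M)$.

The edges are conditionally independent, which proves the claim.

Let $n$ be the number of loops of the soup that belong to $\mathcal J$. The Mecke formula gives
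$$\mathbb P(K=k,\ n=1)\ge\theta\,\mathbb P(K=k,\ \mathcal G,\ n=0).$$
Therefore
$$b(\Delta)\,\mathbb P(K=k)\le\mathbb P(K=k,\ \mathcal G)\le(1+\theta^{-1})\,\mathbb P(K=k,\ n\ge1).$$
On the last event, $p_{yx}\in\widetilde K$. ∎

**Lemma 3.4.** *Let $b_1=b_0/(3\Delta+1)$. For all $\gamma\subset V\setminus k$,*
$$\mathbb E\big[\widetilde\mu(\widetilde K,\gamma)\mid K=k\big]\ge\mu(k,\gamma)+b_1I(k,\gamma).$$

*Proof.* For each $x\in S$, choose a neighbour $y\in k$ and write $p_x=p_{yx}$. Killing the cable Brownian motion at $p_x$ raises the conductance from $x$ towards $y$ from $1$ to $4/3$. It thus replaces $\rho_x$ by $\rho_x+1/3$. We consider three disjoint classes of cable loops that meet $\gamma$.

- The loops that meet $k$ have mass $\mu(k,\gamma)$, and they all meet $\widetilde K$.

- Consider the loops whose print is non-constant, avoids $k$ and meets $S$. They have mass $\mu_k(S,\gamma)$. Given the print, choose one of its vertices $x\in S$. The loop visits $p_x$ with conditional probability at least $1-\rho_x/(\rho_x+\frac13)\ge1/(3\Delta+1)$.

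- For $x\in S\cap\gamma$, the loops that visit $x$ and $p_x$ and no other vertex have mass $\log(1+1/(3\rho_x))\ge1/(3\Delta+1)$.

By Lemma 3.3, a fixed loop through one of the points $p_x$ meets $\widetilde K$ with conditional probability at least $b_0$. The lemma follows from Fubini's theorem. ∎

### 3.3 Conclusion

*Proof of Theorem 1.6.* We may assume that $A\ne\emptyset$. Choose $\lambda_0$ so that Lemma 3.2 holds with $\varepsilon=b_1/2$ for all $\lambda\ge\lambda_0$. Sample $\Gamma$ and $\widetilde K$ independently. Applying in turn Lemma 2.1, Jensen's inequality with Lemma 3.4, and Lemma 3.2, we obtain
$$
\begin{aligned}
\mathbb P(\Gamma\cap A=\emptyset)
&\ge\sum_k\mathbb P(K=k)\sum_{\gamma\subset V\setminus k}\mathbb P(\Gamma=\gamma)\,\mathbb E\big[e^{\widetilde\mu(\widetilde K,\gamma)/2}\mid K=k\big]\\
&\ge\sum_k\mathbb P(K=k)\sum_{\gamma\subset V\setminus k}\mathbb P(\Gamma=\gamma)\,e^{\mu(k,\gamma)/2+b_1I(k,\gamma)/2}\\
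&\ge\sum_k\mathbb P(K=k)\,\mathbb Q_k(\Gamma\cap k=\emptyset).
\end{aligned}
$$
Since $\mathbb Q_k(\Gamma\cap k=\emptyset)=1$ whenever $k\cap B=\emptyset$, the last sum is at least $\mathbb P(K\cap B=\emptyset)$. Taking complements completes the proof. ∎

## 4 Crossing estimates for cable clusters

In this section, we bound the right-hand side of Theorem 1.6 on the square lattice. The method is the exploration martingale of [LW, DW]. Distances are measured in the supremum norm.

We use two known results about the cable free field in $\Lambda_n$ with boundary value $1$ on the top side and $0$ on the other sides. Let $\mathcal U$ be the closure of the set of points joined to the top side by a path on which the field is positive.

**(F4)** [ALS, Section 2] Sample a Poisson process of excursions from the top side to itself, with intensity one half of the excursion measure. Add the clusters of an independent cable soup in $\Lambda_n$ that meet these excursions. The closure of the resulting set has the law of $\mathcal U$.

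**(F5)** [DW, Section 2] Explore $\mathcal U$ by increasing intrinsic distance from the top side. For a linear functional $X$ of the vertex values, the conditional expectation of $X$ is a continuous martingale. Its quadratic variation is the decrease of the conditional variance of $X$.

We also use a standard random walk estimate (see e.g. [LL]). For $2\le r\le n$, the loops of diameter greater than $r$ that are contained in $\Lambda_n$ have mass at most $C(n/r)^2$. If the killing rate is $m^2\le1$ and $r\ge1/m$, then
$$\widetilde\mu\big(\text{loops of diameter}>r\text{ that meet }\Lambda_n\big)\le C(n/r)^2e^{-bmr}.\tag{4.1}$$

### 4.1 Approaching the boundary

**Lemma 4.1.** *Let $1\le r\le n/2$. The probability that a cluster of the cable soup in $\Lambda_n$ contains both a vertex of $\Lambda_{n/2}$ and a vertex within distance $r$ of $\partial\Lambda_n$ is at most $C/\sqrt{\log(n/r)}$.*

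*Proof.* We may assume that $n/r$ is large. By symmetry, it suffices to bound the probability of the event $F$ that such a cluster exists with the second vertex at height at most $0$.

Add the excursions of (F4). With probability at least $b$, one of them makes a circuit around $\Lambda_{n/2}$ inside $\Lambda_{3n/4}$. On $F$, this circuit meets the cluster. Hence $b\,\mathbb P(F)\le\mathbb P(F')$, where $F'$ is the event that $\mathcal U$ contains a vertex $z$ at height at most $0$ and within distance $r$ of $\partial\Lambda_n$.

Let $f$ be the function of the height that equals $1$ below $n/4$, equals $0$ above $n/2$, and is linear in between. Put
$$X=\sum f(y)\varphi(x),$$
where the sum is over the edges from an interior vertex $x$ to a boundary vertex $y$. Let $u_t$ be the martingale of (F5) associated with $X$. It is nonnegative, since the explored values are nonnegative. Moreover $u_0\le C$, because $\mathbb E[\varphi(x)]\le C/n$ for each term with $f(y)\ne0$.

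For a set $U$ of interior vertices, let $\mathcal E(U)$ be the least Dirichlet energy of a function equal to $f$ on $\partial\Lambda_n$ and to $0$ on $U$. Completing the square shows that $\mathcal E(U)-\mathcal E(\emptyset)$ is the decrease of the variance of $X$ when the field is pinned on $U$. Taking $U$ to be the set of interior vertices of $\mathcal U$, we get
$$\langle u\rangle_\infty\ge\mathcal E(U)-\mathcal E(\emptyset).$$
Using $f$ itself as a test function gives $\mathcal E(\emptyset)\le C$.

On $F'$, the set $U$ contains a path from $z$ to the top row. For each integer $s\in(r,n/4]$, the square of radius $s$ around $z$ therefore contains a path of at most $8s$ edges from $U$ to a boundary vertex where $f=1$. These paths are edge-disjoint, so $\mathcal E(U)\ge\sum_s1/(8s)$. Thus $\langle u\rangle_\infty\ge\frac1{16}\log(n/r)$ on $F'$.

Finally, $u$ is a time-changed Brownian motion that stays nonnegative, so $\mathbb P(\langle u\rangle_\infty\ge T)\le u_0/\sqrt T$. ∎

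**Lemma 4.2.** *Let $2\le r\le D/2$, and keep only the loops of diameter at most $r$ in the cable soup on $\mathbb Z^2$. The probability that a chain of these loops joins $\Lambda_D$ to the complement of $\Lambda_{2D}$ is at most $C/\sqrt{\log(D/r)}$.*

*Proof.* Stop the chain before its first loop that meets $\partial\Lambda_{2D}$. The remaining loops belong to the soup in $\Lambda_{2D}$, and they come within distance $r+1$ of its boundary. Apply Lemma 4.1. ∎

### 4.2 The massive soup

**Lemma 4.3.** *For the cable soup on $\mathbb Z^2$ with killing rate $m^2\in(0,1]$, and all $D\ge1/m$,*
$$\mathbb P(\Lambda_D\leftrightarrow\Lambda_{20D}^c)\le C\exp\big(-(mD)^{1/4}\big).$$

*Proof.* Let $q(D)=\mathbb P(\Lambda_D\leftrightarrow\Lambda_{2D}^c)$. The massive soup is a thinning of the massless one. Take $D_0=L^2/m$ and $r=L/m$, where $L$ is a large constant. By Lemma 4.2 and (4.1),
$$q(D_0)\le C/\sqrt{\log L}+CL^2e^{-bL}.$$

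Now let $D\ge D_0$. Suppose that $\Lambda_{10D}\leftrightarrow\Lambda_{20D}^c$, and that no loop of diameter greater than $D$ meets $\Lambda_{20D}$. Cover each of $\partial\Lambda_{11D}$ and $\partial\Lambda_{18D}$ by a bounded number of boxes $z+\Lambda_D$ centred on it. For one box of each family, a chain of loops of diameter at most $D$ joins $z+\Lambda_D$ to the complement of $z+\Lambda_{2D}$. These two events depend on disjoint sets of loops. By (4.1),
$$q(10D)\le C_1q(D)^2+Ce^{-bmD},$$
where $C_1\ge1$ is a constant.

Choose $L$ large, independently of $m$. Induction then gives $C_1q(10^jD_0)\le\frac12\exp(-2^j)$ for all $j\ge0$.

For $D\ge D_0$, take $j$ with $D\le10^jD_0<10D$. The probability in the lemma is at most $q(10^jD_0)$, and $2^j\ge(mD/L^2)^{0.3}$. The range $D<D_0$ is covered by increasing $C$. ∎

## 5 Proofs of Theorems 1.2, 1.3 and 1.4

In this section, $\lambda_0$ is the constant $\lambda_0(5,2)$ of Theorem 1.6. We apply that theorem to the interior vertices of $\Lambda_N$, where $\rho_x=4+m^2\le5$.

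**Proposition 5.1.** *Let $m\in(0,1]$, $D\ge1/m$ and $x\in\mathbb Z^2$, and let $\phi$ be either $\varphi_N^m$ or $\varphi^m$. The probability that a $*$-path in $\{|\phi|>\lambda_0\}$ joins $x+\Lambda_D$ to the complement of $x+\Lambda_{20D}$ is at most $C\exp(-(mD)^{1/4})$.*

*Proof.* By (F1), the set $\{|\varphi_N^m|>\lambda_0\}$ has the law of the set of high vertices. Consecutive vertices of a $*$-path are within graph distance $2$. A $*$-path of high vertices from $B$ to $A$ therefore implies $B\rightsquigarrow A$. The bound for $\varphi^m_N$ follows from Theorem 1.6 and Lemma 4.3.

The event depends on finitely many vertices, so we can let $N\to\infty$ to obtain the bound for $\varphi^m$. ∎

*Proof of Theorem 1.3.* A $*$-circuit that surrounds the origin and passes through $(j,0)$, with $j\ge1$, has diameter at least $j$. Cover the segment $[2^i,2^{i+1}]\times\{0\}$ by a bounded number of boxes of radius $2^i/100$. By Proposition 5.1, the probability that a $*$-circuit in $\{|\varphi^m|>\lambda_0\}$ surrounds the origin and meets this segment is summable in $i$.

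By the Borel–Cantelli lemma, some box is almost surely surrounded by no such circuit. Planar duality then gives an infinite path in $\{|\varphi^m|\le\lambda_0\}$. ∎

*Proof of Theorem 1.2.* We may assume that $\lambda$ is large. Let $C_0$ be the constant of Lemma A.1, and put $M=\exp(\lambda/(2C_0))$.

If $M>N$, then the second part of Lemma A.1 shows that $\{|\varphi_N|>\lambda\}$ is empty with probability at least $1-Ce^{-\lambda}$.

Otherwise, put $m=M/N\le1$ and write $\varphi_N=\varphi_N^m+\psi$ as in Appendix A. With probability at least $1-Ce^{-\lambda/2}$, we have $\max|\psi|\le\lambda/2$. On this event,
$$\{|\varphi_N|>\lambda\}\subset\{|\varphi_N^m|>\lambda_0\}.$$
Let $D=N/\sqrt M$, so that $mD=\sqrt M$, and cover $\Lambda_N$ by at most $CM$ translates of $\Lambda_D$. By Proposition 5.1, the probability that $\{|\varphi^m_N|>\lambda_0\}$ contains a $*$-path of diameter greater than $40D$ is at most
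$$CM\exp(-M^{1/8})\le C/M.$$
Since $D=N\exp(-\lambda/(4C_0))$, the theorem follows. ∎

*Proof of Theorem 1.4.* We take $m=0$. An edge from $\Gamma$ to its complement is used by no loop, and its endpoint in $\Gamma$ is not high. Every dual path along the edge boundary of $\Gamma$ is therefore $\lambda_0$-clear.

(1) Let $B=\Lambda_{N/2}$, and let $A$ be the set of interior vertices adjacent to $\partial\Lambda_N$. By Theorem 1.6 and Lemma 4.1 with $r=1$,
$$\mathbb P(B\rightsquigarrow A)\le C/\sqrt{\log N}.$$
Outside this event, the outer edge boundary of the connected set $\Gamma$ is the required circuit.

(2) Let $B$ and $A$ be the bottom and top rows of interior vertices in $N\mathcal R$. They are at distance at least $\varepsilon N$ for some $\varepsilon=\varepsilon(\mathcal R)>0$. By Lemma 4.2 and a union bound, the cable loops of diameter at most $\delta N$ join $B$ to $A$ with probability at most
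$$C\varepsilon^{-2}/\sqrt{\log(\varepsilon/\delta)}.$$
Fix $\delta$ so that this is at most $1/2$. Independently, the soup has no loop of diameter greater than $\delta N$ with probability at least $\exp(-C\delta^{-2})$. By Theorem 1.6,
$$\mathbb P(\Gamma\cap A=\emptyset)\ge\tfrac12\exp(-C\delta^{-2}).$$
On this event, the edge boundary of $\Gamma$ contains a dual path that crosses $N\mathcal R$ from left to right, with $\Gamma$ on one side. ∎

## 6 Some further remarks

The main proofs are now complete. In this section, we record two consequences and state what remains open.

### 6.1 Wide paths and random walk

The range $R$ in Theorem 1.6 is arbitrary. The proof of Theorem 1.2 therefore applies to sequences of vertices with steps of any fixed bounded length, with constants depending on that length. In particular, low crossings can be given any fixed width.

Next, wire $\partial\Lambda_N$ into a single vertex, and run a continuous-time random walk from it until its local time there reaches $t$. By the generalized second Ray–Knight theorem [EKMRS], the local times are stochastically dominated by $\frac12(\varphi_N+\sqrt{2t})^2$. The conclusion of Theorem 1.2 thus holds for the set of vertices whose local time exceeds $\frac12(\lambda+\sqrt{2t})^2$.

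### 6.2 Open questions

We have shown that macroscopic low paths exist above some constant height, and we noted in Section 1.2 that they do not exist below another. We have not proved that the transition between these regimes is sharp. Nor have we identified the scaling limit of the exit set, or proved the fractal behaviour conjectured in [AGS].

The clear paths of Theorem 1.4 are low on one side only. Treating both sides at once would require jumps *into* high vertices. The event $\{\Gamma=\gamma\}$ would then depend on loops that avoid $\gamma$, so the proof of Lemma 3.2 does not apply as it stands.

## Appendix A. The long-wavelength part of the field

The covariance of $\varphi_N$ dominates that of $\varphi_N^m$. We can therefore write $\varphi_N=\varphi_N^m+\psi$, where $\psi$ is an independent centred Gaussian field.

**Lemma A.1.** *There exists $C_0$ with the following properties. If $m\le1$ and $M=mN\ge2$, then*
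$$\mathbb P(\max|\psi|>t)\le Ce^{-t}\qquad\text{for all }t\ge C_0\log M.$$
*Also, $\mathbb P(\max|\varphi_N|>t)\le Ce^{-t}$ for all $t\ge C_0\log N$.*

*Proof.* The Dirichlet Laplacian in $\Lambda_N$ has an orthonormal basis of products of sines $e_j$, indexed by $j\in\{1,\dots,2N-1\}^2$. Its eigenvalues $\theta_j$ are comparable to $|j|^2/N^2$. Moreover, $|e_j|\le1/N$ and
$$|e_j(x)-e_j(y)|^2\le CN^{-3}|j|\,|x-y|.$$
The coefficient of $e_j$ in $\psi$ has variance
$$\frac1{\theta_j}-\frac1{\theta_j+m^2}\le\frac{CN^2}{|j|^2}\min\Big(1,\frac{M^2}{|j|^2}\Big).$$
Summing over $j$ gives
$$\operatorname{Var}\psi(x)\le C\log M,\qquad\mathbb E\big[(\psi(x)-\psi(y))^2\big]\le Cm|x-y|.$$

By Dudley's bound, the maximum of $|\psi|$ over a square of side $1/m$ has expectation at most $C\sqrt{\log M}$. Apply the Borell–TIS inequality [AT] in each of the at most $CM^2$ such squares needed to cover $\Lambda_N$. For $t\ge C_0\log M$ and $C_0$ large, we get
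$$\mathbb P(\max|\psi|>t)\le CM^2\exp\Big(-\frac{t^2}{C\log M}\Big)\le Ce^{-t}.$$
The bound for $\varphi_N$ follows from $\operatorname{Var}\varphi_N(x)\le C\log N$ and a union bound. ∎
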